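\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\na{\nabla}
\def\p{\partial}
\def\les{\lesssim}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\fh{\mathfrak{h}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\vr{\varrho}
\def\vp{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Hydrodynamic limit for the Laughlin liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A fractional quantum Hall droplet is expected to move as an incompressible fluid. We derive this motion at filling $1/3$ from the many-body Schr\"odinger equation with Haldane's pseudopotential, a slowly varying external field and a weak Coulomb tail. The state stays in the Laughlin phase, its density solves a surface quasigeostrophic drift equation, and the edge of a droplet follows contour dynamics.
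\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Schr\"odinger equation
\begin{equation}\label{schr}
i\p_t\Psi=\big(\lambda H+U(t)\big)\Psi,\qquad H=\sum_{1\le i<j\le N}p_{ij},
\end{equation}
for $N$ spinless fermions in the lowest Landau level of the plane. We take the magnetic length as unit and identify $x\in\R^2$ with $z\in\mathbb C$. The wave function belongs to $\cH=\bigwedge^N\fh$, where
\[
\fh=\{g(z)e^{-|z|^2/4}\in L^2(\R^2):\ g\text{ entire}\}.
\]
The operator $p_{ij}$ projects the pair $(i,j)$ onto relative angular momentum one, so $H$ is Haldane's model \cite{Hal} of the short-range repulsion. The operator $U$ contains an external potential and the Coulomb tail. The kernel of $H$ is the \emph{Laughlin phase}
\[
\cL_N=\Big\{F(z_1,\dots,z_N)\prod_{i<j}(z_i-z_j)^3e^{-\sum_j|z_j|^2/4}\in L^2:\ F\text{ entire and symmetric}\Big\}.
\]
Constant $F$ gives Laughlin's state \cite{Lau}, a circular droplet of density $\rho_*=1/(6\pi)$.

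The dynamical theory of these states starts from a hydrodynamic hypothesis. Under slowly varying forces the liquid should keep its correlations and follow the electric drift, so that its macroscopic density solves
\begin{equation}\label{drift}
\p_\tau\rho+u\cdot\na\rho=0,\qquad u=\na^\perp\big(V+\kappa|\cdot|^{-1}*\rho\big),\qquad \na^\perp=(-\p_2,\p_1).
\end{equation}
A droplet $\rho=\rho_*\mathbf 1_{\Omega(\tau)}$ is then described by its edge alone. Wen's theory of edge excitations \cite{Wen} quantizes the small oscillations of such a droplet. Wexler and Dorsey \cite{WD} formulated the nonlinear motion with Coulomb interaction as contour dynamics. See \cite{Wie} for formal higher order corrections and \cite{NC} for numerical simulations. For $V=0$, \eqref{drift} is the surface quasigeostrophic (SQG) equation \cite{CMT} and droplets are SQG sharp fronts, which are locally well-posed for smooth initial curves \cite{Rod,Gan,CCG}.

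The static side of this picture is now well understood. Lieb, Rougerie and Yngvason \cite[Theorem 2.1]{LRY} proved that the one-particle density $\rho_\Psi$ of a normalized $\Psi\in\cL_N$ satisfies
\begin{equation}\label{LRY}
\int_{D}\rho_\Psi\le(1+o(1))\,\rho_*|D|\qquad\text{as }N\to\infty
\end{equation}
on discs $D$ of radius $N^\alpha$, for any fixed $\alpha>\frac14$. The bound is uniform in $\Psi$, hence also in the center of $D$, because magnetic translations preserve $\cL_N$. Energy minimizers in $\cL_N$ were studied in \cite{RSY,RY,OR}. Recently the spectral gap conjecture was proved in \cite{OAI}. The planar version obtained there states that
\begin{equation}\label{gap}
\operatorname{spec}H\subset\{0\}\cup[\tfrac1{25},\infty)\qquad\text{for every }N\ge2.
\end{equation}
(It is formulated on the sectors of fixed polynomial degree. These reduce $H$ and span $\cH$.)

Much less is known about the dynamics. P\'erice and Rougerie \cite{PR} derived the drift equation from the Hartree equation with a smooth interaction. Ben Porat \cite{BP} treated the $N$-body problem with logarithmic interaction in a mean-field regime. Neither result includes the strong short-range repulsion that is responsible for the fractional Hall effect. For fermions with such a repulsion and no magnetic field, Nachtergaele and Yau \cite{NY} derived the Euler equations under unproved assumptions on the dynamics. To our knowledge, the hydrodynamic hypothesis has not been derived for any fractional Hall liquid. We prove it at filling $1/3$.

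\begin{theo}\label{informal}
In the scaling \eqref{U}--\eqref{regime} below, let the initial states belong to $\cL_N$ and describe a droplet as $N\to\infty$. Then the distance from the solution of \eqref{schr} to $\cL_N$ tends to zero. Its density converges to the droplet solution of \eqref{drift} for as long as the edge of that droplet stays regular.
\end{theo}

The deformation of the droplet may be large, and the oscillation of the external potential may exceed the gap by any fixed factor. No ergodic hypothesis is made.

\subsection{Scaling and contour dynamics}

Let $P$ be the projection of $L^2(\R^2)$ onto $\fh$. For a function $a$ of $n$ points we write $T(a)=P^{\otimes n}aP^{\otimes n}$. The macroscopic variables are
\[
y=\eps x,\qquad \tau=t/N,\qquad \eps=N^{-1/2}.
\]
Fix $\kappa\ge0$ and a real function $V(\tau,y)$ which is smooth and bounded together with all its derivatives. We take
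\begin{equation}\label{U}
U(t)=T\Big(\sum_jV(t/N,\eps x_j)+\sum_{i<j}W(x_i-x_j)\Big),\qquad W(x)=\frac{\kappa\eps}{\sqrt{|x|^2+d^2}}.
\end{equation}
Here $d\ge 0$ models the thickness of the electron layer \cite{ZD}. The parameters $\lambda\in(0,\infty]$ and $d$ may depend on $N$. With $d_*=\max(1,d)$ we assume
\begin{equation}\label{regime}
d=o(\sqrt N),\qquad \lambda d_*\ge N^\delta\quad\text{for some fixed }\delta>0.
\end{equation}
Let $\Pi$ be the projection onto $\cL_N$ and $\Pi^\perp=1-\Pi$. For $\lambda=\infty$, equation \eqref{schr} stands for $i\p_t\Psi=\Pi U\Pi\Psi$ on $\cL_N$.

Two cases of \eqref{regime} are of particular interest. The first is $\lambda=1$, $d=N^\delta$ with $\delta$ arbitrarily small. The pseudopotential then has strength and range of order one and acts for a time of order $N$, so the limit is not of mean-field type. The second is the exact Coulomb potential $d=0$, with any $\lambda\in[N^\delta,\infty]$.

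\begin{defi}\label{regular}
A \emph{regular solution} of \eqref{drift} on $[0,\tau_0]$ is a probability density $\rho(\tau)$ of one of the following two kinds.

(a) A droplet $\rho=\rho_*\mathbf 1_{\Omega(\tau)}$. The boundary of the bounded open set $\Omega(\tau)$ consists of finitely many disjoint simple closed curves with regular parametrizations in $C^1([0,\tau_0];C^2(\mathbb T))$. Its outward normal velocity is
\begin{equation}\label{contour}
v_n(y)=n(y)\cdot\na^\perp V(\tau,y)-\kappa\rho_*\int_{\p\Omega(\tau)}\frac{n(y)\cdot n^\perp(y')}{|y-y'|}\,ds(y'),
\end{equation}
where $n$ is the outer unit normal and $n^\perp=(-n_2,n_1)$.

(b) For $\kappa>0$, a compactly supported solution $\rho\in C^2([0,\tau_0]\times\R^2)$.
\end{defi}

For a single counterclockwise curve $y(\gamma,\tau)$, \eqref{contour} is the normal component of the contour dynamics equation
\[
\p_\tau y(\gamma)=\na^\perp V(\tau,y(\gamma))+\frac{\kappa}{6\pi}\int_{\mathbb T}\frac{\p_\gamma y(\gamma)-\p_\gamma y(\gamma')}{|y(\gamma)-y(\gamma')|}\,d\gamma'.
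\]
We regard $\vr_N(\tau)=N^{-1}\sum_j\delta_{\eps x_j}$ as a random probability measure under the law $|\Psi_N(N\tau)|^2$, and write $\E$ for the expectation. Probability measures carry the weak topology. The precise form of Theorem \ref{informal} is the following.

\begin{theo}\label{main}
Assume \eqref{U}--\eqref{regime}, and let $\Psi_N$ solve \eqref{schr} with normalized data $\Psi_N(0)\in\cL_N$.

\textup{(i)} For every $M>0$ there is $C$, independent of $N$ and of the data, such that
\begin{equation}\label{noheat}
\sup_{|t|\le N^M}\|\Pi^\perp\Psi_N(t)\|\le C\,\frac{\log N}{\lambda d_*}.
\end{equation}

\textup{(ii)} Let $\rho$ be a regular solution on $[0,\tau_0]$, and suppose that $\vr_N(0)\to\rho(0)$ in probability. Then for every bounded continuous $h$,
\[
\lim_{N\to\infty}\ \sup_{0\le\tau\le\tau_0}\E\Big|\int h\,d\vr_N(\tau)-\int h\,\rho(\tau)\,dy\Big|=0.
\]
\end{theo}

Every probability density $0\le\rho(0)\le\rho_*$ is the limit of such initial data; see Appendix \ref{app}.

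\subsection{On the proof}

For a test function $\vp(y)$ let $A_\vp=T(\sum_j\vp(\eps x_j))$. Then
\begin{equation}\label{heis}
\frac{d}{d\tau}\E\int\vp\,d\vr_N=i\jb{\Psi,[U,A_\vp]\Psi}+i\lambda\jb{\Psi,[H,A_\vp]\Psi}.
\end{equation}
The first term gives the drift (Section \ref{sec:drift}). The second is a stress. A priori it is only $O(\lambda)$, and to show that it vanishes we must rule out heating. Conservation of energy does not do this, because a potential energy of order $N$ is available. Moreover, $\lambda H+U$ need not have a gap.

We therefore follow $H$ in the frame that moves with $U$. Since $p_{ij}$ does not involve the center of mass of the pair, it feels only second derivatives of the potential. The same cancellation underlies the long wavelength analysis of \cite{GMP}. We factor $H=B^*B$, where $\|B\|\les\sqrt N$, and show in Section \ref{sec:comm} that the $k$-th derivative of $B$ in the moving frame is $O((d_*^{-1}\log N)^k)$ in operator norm. The volume factor has disappeared from this bound. Together with \eqref{gap}, it allows us in Section \ref{sec:prop} to construct almost invariant subspaces close to $\cL_N$, in the manner of Nenciu \cite{Nen}. Adiabatic theorems for extended lattice systems \cite{BDF,Teu} instead control local observables through Lieb--Robinson bounds. We obtain an estimate in norm, and neither the infinite dimension of $\cL_N$ nor the range of $W$ is an obstacle.

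The limit is identified in Sections \ref{sec:stab} and \ref{sec:proof}. By \eqref{noheat} and \eqref{LRY}, every limiting density is at most $\rho_*$. Its difference from a droplet thus has a sign on each side of the edge, and we measure it against the signed distance, as is done for two-phase flows in \cite{FH}. The Coulomb singularity costs one logarithm, which Osgood's lemma tolerates. For smooth solutions we use the modulated energy \cite{Bre,Due,Ser}.

\begin{rema}
The case in which $\lambda$ and $d$ both stay bounded is not covered by \eqref{regime}, and we do not treat it. Theorem \ref{main} concerns the leading order and says nothing about quantum fluctuations of the edge. The proof carries over to the filling factors $1/5,1/7,\dots$ if the analogue of \eqref{gap} is assumed.
\end{rema}

\section{Commutator estimates for the pseudopotential}\label{sec:comm}

From now on $N$ is large. Implicit constants may depend on $\kappa,\delta,V$ and on test functions, but not on $N,\lambda,d,t$. We set
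\begin{equation}\label{param}
\eta=\eps\log N,\qquad \nu=\frac{\log N}{d_*},\qquad \mu=\frac\nu\lambda .
\end{equation}
By \eqref{regime}, $\eta\le\nu\le\log N$ and $\mu\le N^{-\delta}\log N$. We also write $\jb{x}=(1+|x|^2)^{1/2}$ and
\[
\sigma(x)=\jb{x}^{-3},\qquad f_k(x)=\eps(d_*+|x|)^{-k}.
\]

\subsection{Preliminaries}

Let $X=(x_1,\dots,x_n)$, with $n$ independent of $N$. A \emph{weight} is a positive function satisfying $m(X')\le C\jb{X-X'}^Cm(X)$. The functions $\sigma(x_i-x_j)$ and $f_k(x_i-x_j)$ are weights, uniformly in $N$ and $d$.

We write $A\in\cK(m)$ if $A=P^{\otimes n}AP^{\otimes n}$ and its kernel satisfies
\[
|A(X',X)|\le C_M\,m(X)\jb{X-X'}^{-M}\qquad\text{for all }M.
\]
This class is stable under adjoints. Since $|P(x',x)|=(2\pi)^{-1}e^{-|x-x'|^2/4}$, we have $P^{\otimes n}\in\cK(1)$, and $A\in\cK(m)$ implies $A\otimes P\in\cK(m)$. A family of functions $r_X$ on $\R^{2n}$, indexed by $X$, is said to have \emph{size} $m$ if for some fixed $M_0$
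\[
\int|r_X(X')|\jb{X'-X}^{-M_0}dX'\les m(X).
\]

\begin{lemm}\label{chain}
Let $A_i\in\cK(m_i)$ for $0\le i\le k$, and let $r^i_X$ have size $m_i'$ for $1\le i\le k$. Then for every $M$,
\[
\big|(A_0r^1_XA_1\cdots r^k_XA_k)(X',X)\big|\les\jb{X-X'}^{-M}\prod_im_i(X)\prod_im_i'(X).
\]
\end{lemm}

\begin{proof}
The kernel is an integral over chains $X',X^1,\dots,X^k,X$. Let $\Lambda$ be the product of the brackets $\jb{\cdot}$ of the $k+1$ consecutive differences. Both $\jb{X'-X}$ and all $\jb{X^i-X}$ are $\les\Lambda$. The product of the kernels of the $A_i$ is therefore $\les\Lambda^{-M'}\prod m_i(X)$ for every $M'$. It suffices to take $M'=M+kM_0$ and integrate.
\end{proof}

In particular $\cK(m)\cK(m')\subset\cK(mm')$. We shall also use the following rule. Suppose that $A\in\cK(m)$, and that for each $X$ we are given an affine function $\ell_X$ such that $T(\ell_X)$ commutes with $A$. A constant is always allowed. Then
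\begin{equation}\label{rule}
a-\ell_X\text{ has size }m'\quad\Longrightarrow\quad[T(a),A]\in\cK(mm').
\end{equation}
Indeed, the kernel at $(X',X)$ does not change if $a$ is replaced by $a-\ell_X$, and Lemma \ref{chain} applies.

If $A\in\cK(m)$ acts on $n$ of the variables of $\Phi,\Psi\in\fh^{\otimes N}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{schur}
|\jb{\Phi,A\Psi}|\les\Big(\int m|\Phi|^2\Big)^{1/2}\Big(\int m|\Psi|^2\Big)^{1/2}.
\end{equation}

Let $W_*$ be $W$ with $d$ replaced by $d_*$, and let $L_x$ be the affine Taylor polynomial of $W_*$ at $x$.

\begin{lemm}\label{taylor}
The family $W-W_*(x)$ has size $f_2(x)$, and $W-L_x$ has size $f_3(x)$.
\end{lemm}

\begin{proof}
We have $|\na W_*|\les f_2$ and $|\na^2W_*|\les f_3$. Hence
\[
|W_*(x')-W_*(x)|\les\jb{x'-x}^3f_2(x),\qquad|W_*(x')-L_x(x')|\les\jb{x'-x}^5f_3(x).
\]
This proves both claims for $W_*$, with $M_0=10$. If $d\ge1$ then $W=W_*$. Otherwise $d_*=1$ and $|W-W_*|(x')\les\eps|x'|^{-1}\jb{x'}^{-2}$. The integral of this function against $\jb{x'-x}^{-10}$ is $\les\eps\jb x^{-3}\les f_3(x)\le f_2(x)$.
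\end{proof}

It follows from these lemmas and \eqref{schur} that $U(t)$ is bounded for each $N$. It is smooth in $t$, so \eqref{schr} has a unitary propagator. We sum over particles by means of the Pauli principle.

\begin{lemm}\label{pauli}
Let $\Theta\in\bigwedge^k\fh$, $k\le N$. For all $h\ge0$ and $x\in\R^2$,
\[
\sum_{j}\int h(x_j)|\Theta|^2\le\frac{\|\Theta\|^2}{2\pi}\int h,\qquad\qquad\sum_{j}\int f_2(x-x_j)|\Theta|^2\les\eta\|\Theta\|^2.
\]
\end{lemm}

\begin{proof}
The one-particle density matrix of $\Theta$ is at most $\|\Theta\|^2P$, and $P(x,x)=1/(2\pi)$. This is the first bound. It shows that the region $|x-x_j|\le\sqrt N$ contributes $\les\eps\log N\|\Theta\|^2$ to the second sum. Outside that region $f_2\le\eps/N$, and there are at most $N$ terms.
\end{proof}

\subsection{Control of iterated commutators}

In the orthogonal coordinates $x_\pm=(x_1\pm x_2)/\sqrt2$, the operator $p_{12}$ is the tensor product of $P$ in $x_+$ and the rank one projection onto $z_-e^{-|z_-|^2/4}$. Hence $p_{12}\in\cK(\jb{x_1-x_2}^{-M})$ for every $M$. It commutes with $T(\ell)$ whenever $\ell$ is affine and depends on $x_1,x_2$ only through $x_1+x_2$. It also commutes with $T(W(x_1-x_2))$, since $W$ is radial. For $\vp\in C^2_b(\R^2)$, we claim that
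\begin{align}
\big[T\big(\vp(\eps x_1)+\vp(\eps x_2)\big),p_{12}\big]&\in\cK\big(\eps^2\sigma(x_1-x_2)\big),\label{first1}\\
\big[T\big(W(x_1-x_3)+W(x_2-x_3)\big),p_{12}\big]&\in\cK\big(\sigma(x_1-x_2)f_3(x_1-x_3)\big).\label{first2}
\end{align}
To see this, apply \eqref{rule} with
\begin{align*}
\ell_X(X')&=2\vp(\eps x_1)+\eps\na\vp(\eps x_1)\cdot(x_1'+x_2'-2x_1),\\
\ell_X(X')&=L_{x_1-x_3}(x_1'-x_3')+L_{x_1-x_3}(x_2'-x_3'),
\end{align*}
respectively. The remainders have sizes $\eps^2\jb{x_1-x_2}^2$ and $f_3(x_1-x_3)\jb{x_1-x_2}^{10}$. The decay of $p_{12}$ absorbs the powers of $\jb{x_1-x_2}$.

Let $\cH'=\bigwedge^2\fh\otimes\bigwedge^{N-2}\fh$, and define
\[
B=\binom N2^{1/2}p_{12}:\cH\to\cH'.
\]
By antisymmetry, $B^*B=H$. The operator $U(t)$ is defined on $\fh^{\otimes N}$ and preserves both $\cH$ and $\cH'$. On operators between these spaces we introduce the derivation
\[
\cD A=\p_tA+i[U(t),A].
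\]

\begin{prop}\label{iterated}
We have $\|B\|\les\sqrt N$, and $\|\cD^kB\|\le C_k\nu^k$ for every $k\ge1$.
\end{prop}

\begin{proof}
We first show that $\cD^kp_{12}$ is a sum of at most $C_k$ expressions
\begin{equation}\label{tree}
{\sum}'\,A_{1,2,j_3,\dots,j_n},\qquad2\le n\le k+2.
\end{equation}
Here $\sum'$ runs over distinct $j_3,\dots,j_n\in\{3,\dots,N\}$, and the $n$-particle operator $A$ satisfies, for all $l\ge0$,
\[
\p_t^lA\in\cK\big(d_*^{-1}\eta^{k+2-n+l}\,m\big),\qquad m=\sigma(x_1-x_2)\prod_{i=3}^nf_2(x_i-x_{\pi(i)}),
\]
for some indices $\pi(i)<i$.

For $k=1$ this follows from \eqref{first1} and \eqref{first2}. Indeed $\eps^2\le\eta/d_*$ and $f_3\le f_2/d_*$, and each time derivative of $V(t/N,\cdot)$ gains a factor $N^{-1}\le\eta$.

Now apply $\cD$ to \eqref{tree}. The time derivative gains $\eta$ by hypothesis. The terms of $U$ that involve none of the $n$ particles commute with $A$. For the other terms we use \eqref{rule} with constant $\ell_X$. The external potential on one of the $n$ particles, or the interaction between two of them, gains $\eps\le\eta$. The interaction between particle $i$ and a new particle raises $n$ by one and multiplies the weight by $f_2(x_{n+1}-x_i)$. Time derivatives of these commutators are handled by Leibniz's rule. This completes the induction.

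Let $\Phi\in\cH'$ and $\Psi\in\cH$ be unit vectors. With $x_1,x_2,x_{j_3},\dots,x_{j_{n-1}}$ fixed, both are antisymmetric in the remaining variables. Lemma \ref{pauli} therefore lets us sum over $j_n$, then over $j_{n-1}$, and so on, gaining $\eta$ each time:
\[
{\sum}'\!\int m|\Phi|^2\les\eta^{n-2},\qquad{\sum}'\!\int m|\Psi|^2\les\eta^{n-2}\int\sigma(x_1-x_2)|\Psi|^2\les\frac{\eta^{n-2}}N.
\]
The last step uses Lemma \ref{pauli} and the antisymmetry of $\Psi$ in $x_2,\dots,x_N$. By \eqref{schur} and the Cauchy--Schwarz inequality for $\sum'$, we obtain $|\jb{\Phi,(\cD^kp_{12})\Psi}|\les d_*^{-1}\eta^kN^{-1/2}$. Thus
\[
\|\cD^kB\|\les\sqrt N\,d_*^{-1}\eta^k=\nu\eta^{k-1}\le\nu^k.
\]
The same argument applied to $p_{12}\in\cK(\sigma(x_1-x_2))$ gives $\|B\|\les\sqrt N$.
\end{proof}

\subsection{Control of the stress}

\begin{prop}\label{stress}
For $\vp\in C_b^2(\R^2)$ we have $\|[H,A_\vp]\|\les1$ and $\|[H,A_\vp]\Pi\|\les\eps$.
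\end{prop}

\begin{proof}
For a pair $e=\{i,j\}$ let $q_e=[p_e,A_\vp]$. This operator acts only on the pair $e$, and it belongs to $\cK(\eps^2\sigma(x_i-x_j))$ by \eqref{first1}. Then \eqref{schur} and Lemma \ref{pauli} give $\|\sum_eq_e\|\les\eps^2N=1$.

Next let $\Psi\in\cL_N$ be a unit vector, so that $p_e\Psi=0$ and $q_e\Psi=p_eq_e\Psi$ for every $e$. We expand
\[
\|[H,A_\vp]\Psi\|^2=\sum_{e,e'}\jb{q_e\Psi,q_{e'}\Psi}.
\]
If $e$ and $e'$ are disjoint, the summand is $\jb{q_ep_{e'}\Psi,q_{e'}\Psi}=0$. The other summands are expectations of operators of the form
\[
q_{12}^*q_{12}\in\cK\big(\eps^4\sigma(x_1-x_2)\big),\qquad q_{12}^*q_{13}\in\cK\big(\eps^4\sigma(x_1-x_2)\sigma(x_1-x_3)\big).
\]
By \eqref{schur} and Lemma \ref{pauli}, their sum is $\les\eps^4N=\eps^2$.
\end{proof}

\section{Commutator estimates for the drift}\label{sec:drift}

Let $c_r(y)=(|y|^2+r^2)^{-1/2}$, so that $W(x)=\kappa\eps^2c_{\eps d}(\eps x)$. Define
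\begin{equation}\label{QN}
Q_N^\vp(\vr)=\frac\kappa2\iint\na^\perp c_{\eps d_*}(y-y')\cdot\big(\na\vp(y)-\na\vp(y')\big)\,d\vr(y)\,d\vr(y').
\end{equation}

\begin{prop}\label{propdrift}
For real $\vp\in C_b^2(\R^2)$ and every unit vector $\Psi\in\cH$,
\[
i\jb{\Psi,[U,A_\vp]\Psi}=\E\Big[\int\na^\perp V\cdot\na\vp\,d\vr_N+Q_N^\vp(\vr_N)\Big]+O(\eta).
\]
\end{prop}

\begin{proof}
On the entire factor of a function in $\fh$, $T(z)$ acts as multiplication by $z$ and $T(\bar z)$ as $2\p_z$. Hence for affine functions,
\begin{equation}\label{ccr}
i[T(\ell),T(\ell')]=\sum_j\na_j^\perp\ell\cdot\na_j\ell'.
\end{equation}

For the external potential, expand $V(\tau,\eps\,\cdot)$ and $\vp(\eps\,\cdot)$ to first order at the point $x$ where the kernel is evaluated. The constant terms drop out of the commutator. The linear terms have size $\eps$ and the remainders have size $\eps^2$. The function $b_1(x)=\eps^2(\na^\perp V\cdot\na\vp)(\eps x)$ satisfies $|\na b_1|\les\eps^3$. By \eqref{ccr} and Lemma \ref{chain},
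\[
i\big[T(V(\tau,\eps\,\cdot)),T(\vp(\eps\,\cdot))\big]-T(b_1)\in\cK(\eps^3).
\]
The sum of these errors over all particles is $O(N\eps^3)=O(\eps)$.

For the interaction, write $W_{12}(X)=W(x_1-x_2)$ and $a(X)=\vp(\eps x_1)+\vp(\eps x_2)$. Fix $X$, put $x=x_1-x_2$ and $\xi_\pm=\frac\eps2(\na\vp(\eps x_1)\pm\na\vp(\eps x_2))$, and split $a=\ell_++\ell_-+r$, where
\[
\ell_+(X')=a(X)+\xi_+\cdot(x_1'+x_2'-x_1-x_2),\qquad\ell_-(X')=\xi_-\cdot(x_1'-x_2'-x).
\]
Then $r$ has size $\eps^2$ and $\ell_-$ has size $\eps^2\jb x$. The operator $T(\ell_+)$ acts on the center of mass, so it commutes with $T(W_{12})$. Regarding $L_x$ as a function of $x_1'-x_2'$, we get
\[
[T(W_{12}),T(a)]=[T(L_x),T(\ell_-)]+[T(W_{12}-L_x),T(\ell_-)]+[T(W_{12}-W_*(x)),T(r)].
\]
Since $\jb xf_3(x)\le f_2(x)$, Lemmas \ref{chain} and \ref{taylor} bound the kernels of the last two terms at $(X',X)$ by $C_M\eps^2f_2(x)\jb{X-X'}^{-M}$. By \eqref{ccr}, $i[T(L_x),T(\ell_-)]$ is the constant
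\[
b_2(X)=\eps\na^\perp W_*(x_1-x_2)\cdot\big(\na\vp(\eps x_1)-\na\vp(\eps x_2)\big).
\]
Moreover $|\na b_2|\les\eps^2f_2(x_1-x_2)$. Consequently
\[
i[T(W_{12}),T(a)]-T(b_2)\in\cK\big(\eps^2f_2(x_1-x_2)\big).
\]
By \eqref{schur} and Lemma \ref{pauli}, the sum of these errors over all pairs is $O(\eps^2N\eta)=O(\eta)$. Finally, $\sum_{i<j}b_2(x_i,x_j)=Q_N^\vp(\vr_N)$.
\end{proof}

\section{Propagation of the Laughlin phase}\label{sec:prop}

Let $G$ be the inverse of $H$ on $\cL_N^\perp$, extended by zero on $\cL_N$, and let $Y=\Pi^\perp U\Pi$.

\begin{lemm}\label{resolvent}
For all $k\ge0$, $\|\cD^k\Pi\|+\|\cD^kG\|\le C_k\nu^k$ and $\|\cD^kY\|\le C_k\nu^{k+1}$.
\end{lemm}

\begin{proof}
On $\cH\oplus\cH'$ consider the self-adjoint operator
\[
\mathbb B=\begin{pmatrix}0&B^*\\B&0\end{pmatrix},\qquad\mathbb B^2=\begin{pmatrix}H&0\\0&BB^*\end{pmatrix}.
\]
The nonzero spectra of $B^*B$ and $BB^*$ coincide. By \eqref{gap}, the resolvent $R(\zeta)=(\mathbb B-\zeta)^{-1}$ thus has norm at most $10$ on the circle $|\zeta|=\frac1{10}$. From $\cD R=-R(\cD\mathbb B)R$ and Proposition \ref{iterated}, we get $\|\cD^kR\|\le C_k\nu^k$ on this circle. The operators $\Pi$ and $G$ are the upper left blocks of
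\[
-\frac1{2\pi i}\oint R(\zeta)\,d\zeta\qquad\text{and}\qquad\frac1{2\pi i}\oint R(\zeta)\,\frac{d\zeta}{\zeta^2},
\]
which proves the first bound. The second follows from $Y=-i\Pi^\perp(\cD\Pi)\Pi$.
\end{proof}

\begin{prop}\label{adiabatic}
Let $\lambda<\infty$, and let $\Psi$ solve \eqref{schr} with normalized $\Psi(0)\in\cL_N$. Then for every $n\ge1$,
\[
\|\Pi^\perp\Psi(t)\|\le C_n\big(\mu+|t|\,\nu\mu^n\big).
\]
\end{prop}

\begin{proof}
Write $A\in\cO_j$ if $\|\cD^kA\|\le C_k\mu^j\nu^k$ for all $k\ge0$ and all $t$. Then $\cO_i\cO_j\subset\cO_{i+j}$ and $\lambda^{-1}\cD\,\cO_j\subset\cO_{j+1}$. Lemma \ref{resolvent} says that $\Pi,G\in\cO_0$ and $\lambda^{-1}Y,\ \lambda^{-1}Y^*\in\cO_1$.

Let $K=\lambda H+U$. We look for $E(t)=\Pi^\perp E(t)\Pi$ such that the range of $J=\Pi+E$ is almost invariant. A direct computation gives
\begin{equation}\label{riccati}
i\p_tJ-KJ+J\Pi UJ=\lambda\big(S(E)-HE\big),
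\end{equation}
where
\[
S(E)=\lambda^{-1}\big(i\Pi^\perp(\cD E)\Pi-Y+EY^*E\big).
\]
Define $E_0=0$ and $E_{j+1}=GS(E_j)$. All $E_j$ belong to $\cO_1$. If $E,E'\in\cO_1$ and $E-E'\in\cO_j$, then $S(E)-S(E')\in\cO_{j+1}$. By induction, $E_j-E_{j-1}\in\cO_j$. We now take $E=E_n$. Since $HE_n=S(E_{n-1})$, the right-hand side of \eqref{riccati} is
\[
\mathcal R=\lambda\big(S(E_n)-S(E_{n-1})\big),\qquad\|\mathcal R\|\les\lambda\mu^{n+1}=\nu\mu^n.
\]

Let $\widetilde\Pi=J(1+E^*E)^{-1}J^*$ be the orthogonal projection onto the range of $J$. Then $\|\widetilde\Pi-\Pi\|\les\mu$. The operator $Z=i\p_t\widetilde\Pi-[K,\widetilde\Pi]$ is skew-adjoint and off-diagonal with respect to $\widetilde\Pi$, so $\|Z\|=\|Z\widetilde\Pi\|$. Differentiating $\widetilde\Pi J=J$ and using \eqref{riccati}, we find
\[
ZJ=\widetilde\Pi^\perp(i\p_tJ-KJ)=\widetilde\Pi^\perp\mathcal R.
\]
As $\|J\Phi\|\ge\|\Phi\|$ on $\cL_N$, it follows that $\|Z\|\le\|\mathcal R\|$. Finally,
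\[
(i\p_t-K)\big(\widetilde\Pi^\perp\Psi\big)=-Z\Psi.
\]
Duhamel's formula gives $\|\widetilde\Pi^\perp(t)\Psi(t)\|\les\mu+|t|\nu\mu^n$, and we may replace $\widetilde\Pi$ by $\Pi$.
\end{proof}

We can now show that the quantum evolution approximately solves \eqref{drift}. Call a real function $\vp(\tau,y)$ \emph{admissible} if $\vp,\p_\tau\vp,\na\vp,\na^2\vp$ are bounded and continuous on $[0,\tau_0]\times\R^2$, and set
\[
\cF_N^\vp(\vr)=\int(\p_\tau\vp+\na^\perp V\cdot\na\vp)\,d\vr+Q_N^\vp(\vr).
\]
With $y_j=\eps x_j$, the potential energy per particle at time $t=N\tau$ is
\begin{equation}\label{IN}
I_N(\tau)=\frac1N\jb{\Psi,U\Psi}=\E\Big[\int V\,d\vr_N+\frac\kappa{2N^2}\sum_{i\ne j}c_{\eps d}(y_i-y_j)\Big].
\end{equation}

\begin{prop}\label{weak}
Let $\Psi$ be as in Theorem \ref{main} and let $\vp$ be admissible. Uniformly on $[0,\tau_0]$,
\begin{align}
\frac d{d\tau}\E\int\vp\,d\vr_N&=\E\,\cF_N^\vp(\vr_N)+o(1),\label{weakform}\\
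I_N(\tau)-I_N(0)&=\int_0^\tau\E\int\p_\tau V\,d\vr_N\,d\tau'+o(1).\label{energy}
\end{align}
\end{prop}

\begin{proof}
Let $\lambda<\infty$. Proposition \ref{adiabatic} with large $n$ gives $\|\Pi^\perp\Psi\|\les\mu$ for $0\le t\le N\tau_0$. Since $\Pi[H,A_\vp]\Pi=0$, Proposition \ref{stress} yields
\[
\lambda|\jb{\Psi,[H,A_\vp]\Psi}|\les\lambda(\eps\mu+\mu^2)=\nu(\eps+\mu)\to0.
\]
Together with \eqref{heis} and Proposition \ref{propdrift}, this proves \eqref{weakform}. For \eqref{energy} we integrate $\frac d{dt}\jb{\Psi,(\lambda H+U)\Psi}=\jb{\Psi,\p_tU\,\Psi}$ and use
\[
\frac\lambda N\jb{\Psi,H\Psi}\le\frac\lambda N\|B\|^2\|\Pi^\perp\Psi\|^2\les\nu\mu\to0.
\]

For $\lambda=\infty$, \eqref{energy} holds with no error. The right-hand side of \eqref{heis} is replaced by $i\jb{\Psi,(U\Pi A_\vp-A_\vp\Pi U)\Psi}$. This differs from $i\jb{\Psi,[U,A_\vp]\Psi}$ by at most $2\|Y\|\,\|\Pi^\perp A_\vp\Pi\|$. We have $\|Y\|\les\nu$ and
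\begin{equation}\label{offdiag}
\|\Pi^\perp A_\vp\Pi\|=\|G[H,A_\vp]\Pi\|\les\eps,
\end{equation}
so the difference tends to zero.
\end{proof}

\section{Stability for the limit equation}\label{sec:stab}

Let $\cA$ be the set of probability densities $\vr$ with $0\le\vr\le\rho_*$. We denote by $Q^\vp$ and $\cF^\vp$ the functionals $Q^\vp_N$ and $\cF^\vp_N$ with $c_{\eps d_*}$ replaced by $c_0$. For $w\in L^1\cap L^\infty$ put $\psi_w=\kappa c_0*w$ and $u_w=\na^\perp\psi_w$. The field $u_w$ is divergence free. It lies in $L^2$, since its components are multiples of Riesz transforms of $w$. Symmetrizing the principal value integral gives
\[
Q^\vp(w)=\int w\,u_w\cdot\na\vp.
\]

Fix a regular solution $\rho$, with velocity $u=\na^\perp V+u_\rho$. For $\vr\in\cA$ and $w=\vr-\rho(\tau)$ we then have
\begin{equation}\label{Fsplit}
\cF^\vp(\vr)=\int\vr\,(\p_\tau\vp+u\cdot\na\vp)+\int\vr\,u_w\cdot\na\vp.
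\end{equation}
In each case of Definition \ref{regular} we define an error $\cE_\tau(\vr)\ge0$, which vanishes only for $\vr=\rho(\tau)$, and its formal rate of change $\cG_\tau(\vr)$. We prove that, uniformly in $\vr\in\cA$ and $\tau\in[0,\tau_0]$,
\begin{equation}\label{osgood}
|\cG_\tau(\vr)|\les\omega(\cE_\tau(\vr)),\qquad\omega(r)=r\log(e+1/r).
\end{equation}
The function $\omega$ is increasing and concave, and $\omega(0)=0$.

\subsection{Estimates for droplets}

Let $s(\tau,y)$ be the signed distance to $\p\Omega(\tau)$, positive outside. In a tubular neighborhood $|s|<2s_0$ it is $C^2$ in $y$ and $C^1$ in $\tau$. If $y_0$ is the boundary point nearest to $y$, then $\na s=n(y_0)$ and $\p_\tau s=-v_n(y_0)$. Choose $\chi$ smooth, odd and nondecreasing, with $\chi(s)=s$ near $0$ and $\chi$ constant on $[s_0,\infty)$. Then $\vp=\chi(s)$ is admissible. Set
\[
\cE_\tau(\vr)=\int\vp\,w,\qquad\cG_\tau(\vr)=\cF^\vp(\vr)-\frac d{d\tau}\int\vp\rho.
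\]
Because $0\le\vr\le\rho_*$, we have $w\le0$ in $\Omega$ and $w\ge0$ outside. Hence $\cE_\tau(\vr)=\int|\vp||w|$.

\begin{prop}\label{stabdrop}
For a droplet, \eqref{osgood} holds.
\end{prop}

\begin{proof}
Since $\vp$ vanishes on $\p\Omega$, we have $\frac d{d\tau}\int\vp\rho=\int\rho\,\p_\tau\vp$. For the same reason $\vp\rho$ is Lipschitz with compact support and gradient $\rho\na\vp$. Therefore $\int\rho\,u\cdot\na\vp=\int\rho\,u_w\cdot\na\vp=0$, and \eqref{Fsplit} becomes
\begin{equation}\label{G1}
\cG_\tau(\vr)=\int w\,(\p_\tau\vp+u\cdot\na\vp)+Q^\vp(w).
\end{equation}

In the tubular neighborhood,
\[
\p_\tau\vp+u\cdot\na\vp=\chi'(s)\big(n(y_0)\cdot u(y)-v_n(y_0)\big),
\]
and outside it the left-hand side vanishes. Off the boundary,
\[
u_\rho(y)=-\kappa\rho_*\int_{\p\Omega}\frac{n^\perp(y')}{|y-y'|}\,ds(y').
\]
For $y'\in\p\Omega$ we have $|n(y_0)\cdot n^\perp(y')|\les|y_0-y'|$ and $|y-y'|\gtrsim|s|+|y_0-y'|$. Comparing with \eqref{contour}, we obtain
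\begin{align*}
|n(y_0)\cdot u(y)-v_n(y_0)|&\les|s|+\int_{\p\Omega}|y_0-y'|\,\Big|\frac1{|y-y'|}-\frac1{|y_0-y'|}\Big|\,ds(y')\\
&\les|s|+|s|\int_{\p\Omega}\frac{ds(y')}{|s|+|y_0-y'|}\les\omega(|s|).
\end{align*}
Thus $|\p_\tau\vp+u\cdot\na\vp|\les\omega(|\vp|)$.

For the second term of \eqref{G1}, symmetry in $y,y'$ gives
\[
|Q^\vp(w)|\les\iint\frac{|w(y)||w(y')|}{|y-y'|}\,dy'dy\le2\int|w(y)|\int_{|\vp(y')|\le|\vp(y)|}\frac{|w(y')|}{|y-y'|}\,dy'\,dy.
\]
Let $h=|\vp(y)|$. For small $h$, the strip $\{|\vp|\le h\}$ meets any disc of radius $r$ in area $\les r\min(r,h)$, and its total area is $\les h$. A dyadic sum in $|y-y'|$ bounds the inner integral by $C\omega(h)$. For $h$ bounded below the same estimate holds, because $w$ is bounded in $L^1\cap L^\infty$. Finally $\int|w|\le2$, so Jensen's inequality yields
\[
|\cG_\tau(\vr)|\les\int|w|\,\omega(|\vp|)\le2\,\omega(\cE_\tau(\vr)).\qedhere
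\]
\end{proof}

\subsection{Estimates for smooth densities}

In case (b), the stream function $\vp=V+\psi_\rho$ is admissible and $u=\na^\perp\vp$. Set
\[
\cE_\tau(\vr)=\frac12\int w\,\psi_w,\qquad\cG_\tau(\vr)=\int\vr\,\p_\tau V-\cF^\vp(\vr)+\frac12\frac d{d\tau}\int\rho\,\psi_\rho.
\]

\begin{prop}\label{stabsmooth}
In case \textup{(b)} we have $|\cG_\tau(\vr)|\les\cE_\tau(\vr)$. In particular, \eqref{osgood} holds.
\end{prop}

\begin{proof}
We have $u\cdot\na\vp=0$ and $u_w\cdot\na\vp=-u\cdot\na\psi_w$. By \eqref{Fsplit} and \eqref{drift},
\[
\cG_\tau(\vr)=-\int\psi_w\,\p_\tau\rho+\int\vr\,u\cdot\na\psi_w=\int w\,u\cdot\na\psi_w.
\]
What remains is the commutator estimate of \cite{Due,Ser}, whose proof we recall. By density in $L^1\cap L^2$ we may assume $w\in C_c^\infty$. Let $\phi$ be the Newtonian potential in $\R^3$ of the surface charge $w$, so that $\psi_w=\kappa\phi(\cdot,0)$. Extend $u$ as a horizontal field independent of the third variable. Integration by parts gives
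\begin{align*}
4\pi\int_{\R^2}w\,\phi&=\int_{\R^3}|\na\phi|^2,\\
4\pi\int_{\R^2}w\,u\cdot\na\phi&=\int_{\R^3}\na u:\Big(\na\phi\otimes\na\phi-\tfrac12|\na\phi|^2I\Big).
\end{align*}
The first identity shows that $\cE_\tau$ is positive definite. Since $\na u$ is bounded, the two together give the estimate.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Part (i) of Theorem \ref{main} is trivial for $\lambda=\infty$. For $\lambda<\infty$ it follows from Proposition \ref{adiabatic}, because $\mu\le N^{-\delta}\log N$ implies $N^M\nu\mu^{n-1}\les1$ when $n$ is large.

For part (ii) we need \eqref{LRY} to hold almost surely in the limit, and not only in the mean. A quantitative statement of this kind is proved in \cite{OR}. Here it follows quickly from \eqref{offdiag}.

\begin{lemm}\label{limit}
Let $\Phi_N\in\cH$ be unit vectors with $\|\Pi^\perp\Phi_N\|\to0$, and let $\vr_N$ be the empirical measure under $|\Phi_N|^2$. Suppose that the measures $\E\vr_N$ are tight. Then every subsequence has a further subsequence along which $\vr_N$ converges in law to a random element $\vr$ of $\cA$. Along it, for every $\vp\in C_b^2$,
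\[
\E\,Q_N^\vp(\vr_N)\to\E\,Q^\vp(\vr),\qquad\frac\kappa{N^2}\,\E\sum_{i\ne j}c_{\eps d}(y_i-y_j)\to\E\int\vr\,\psi_\vr.
\]
\end{lemm}

\begin{proof}
Tightness of the means implies tightness of the laws, so a subsequence converges in law to a random probability measure $\vr$. Fix $0\le h\in C_c^\infty$, and put $a=A_h/N$ and $\alpha=\rho_*\int h$. The function $h(\eps\,\cdot)$ differs uniformly by $o(1)$ from its averages over discs of radius $N^{1/3}$. Hence \eqref{LRY} gives $\Pi a\Pi\le(\alpha+o(1))\Pi$.

The operators $a$ are uniformly bounded, and $\|[a,\Pi]\|\to0$ by \eqref{offdiag}. For every real polynomial $q$ we thus have $\|\Pi^\perp q(a)\Phi_N\|\to0$, and so
\[
\limsup_{N\to\infty}\jb{\Phi_N,q(a)^2(a-\alpha)\Phi_N}\le0.
\]
Moreover $\jb{\Phi_N,a^k\Phi_N}=\E(\int h\,d\vr_N)^k+O(N^{-1})$, because the terms with $k$ distinct particle indices agree exactly. The bounded random variable $\xi=\int h\,d\vr$ therefore satisfies $\E[q(\xi)^2(\xi-\alpha)]\le0$. Letting $q$ approximate $(\,\cdot-\alpha)_+$, we get $\xi\le\alpha$ almost surely. A countable dense family of functions $h$ gives $\vr\in\cA$ almost surely.

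For the last assertion, Lemma \ref{pauli} with $x_i$ fixed yields
\begin{equation}\label{diag}
\frac1{N^2}\,\E\sum_{i\ne j}\frac{\mathbf 1_{|y_i-y_j|\le r}}{|y_i-y_j|}\le r\qquad\text{for all }r>0.
\end{equation}
The corresponding bound for $\vr\otimes\vr$ follows from $\vr\le\rho_*$. Both kernels in the statement are bounded by $C|y-y'|^{-1}$ and converge uniformly on $|y-y'|\ge r/2$. The kernel of $Q_N^\vp$ vanishes on the diagonal. It suffices to cut them off continuously at distance $r$ from the diagonal, let $N\to\infty$, and then let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,\textup{(ii)}]
We first check tightness. Apply \eqref{weakform} to $\vp=\theta(y/R)$, where $\theta\ge0$ is smooth, vanishes for $|y|\le1$ and equals $1$ for $|y|\ge2$. By \eqref{diag} with $r=1$, we have $\E|\cF_N^\vp(\vr_N)|\les1/R$ for $R\ge1$. Hence $\E\vr_N(\tau_N)$ is tight for every sequence $\tau_N\in[0,\tau_0]$. By part (i), Lemma \ref{limit} applies to $\Phi_N=\Psi_N(N\tau_N)$.

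Now let $\vp$ be the test function of Section \ref{sec:stab}. For a droplet, define
\[
e_N=\E\int\vp\,d\vr_N-\int\vp\rho,\qquad g_N=\E\,\cF_N^\vp(\vr_N)-\frac d{d\tau}\int\vp\rho.
\]
For a smooth density, define
\begin{align*}
e_N&=I_N-\E\int\vp\,d\vr_N+\frac12\int\rho\,\psi_\rho,\\
g_N&=\E\Big[\int\p_\tau V\,d\vr_N-\cF_N^\vp(\vr_N)\Big]+\frac12\frac d{d\tau}\int\rho\,\psi_\rho.
\end{align*}
In both cases $e_N$ and $g_N$ are uniformly bounded, by \eqref{diag}. Proposition \ref{weak} gives
\begin{equation}\label{integral}
e_N(\tau)=e_N(0)+\int_0^\tau g_N(\tau')\,d\tau'+o(1)
\end{equation}
uniformly on $[0,\tau_0]$. Suppose that $\tau_N\to\tau$ and that $\vr_N(\tau_N)$ converges in law to $\vr$ along a subsequence. Then Lemma \ref{limit} and \eqref{IN} show that, along this subsequence,
\begin{equation}\label{conv}
e_N(\tau_N)\to\E\,\cE_\tau(\vr).
\end{equation}
If $\tau_N=\tau$, we likewise have $g_N(\tau)\to\E\,\cG_\tau(\vr)$. In particular, the assumption on the data implies $e_N(0)\to0$.

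Let $\bar e(\tau)=\limsup_Ne_N(\tau)$. This function is bounded and measurable, and it is nonnegative by \eqref{conv}. Fix $\tau$, choose a subsequence realizing $\limsup_Ng_N(\tau)$, and extract a limit $\vr$. By Propositions \ref{stabdrop} and \ref{stabsmooth} and Jensen's inequality,
\[
\limsup_Ng_N(\tau)=\E\,\cG_\tau(\vr)\le C\omega\big(\E\,\cE_\tau(\vr)\big)\le C\omega(\bar e(\tau)).
\]
Fatou's lemma in \eqref{integral} now gives
\[
\bar e(\tau)\le C\int_0^\tau\omega(\bar e(\tau'))\,d\tau'.
\]
Since $\int_0^1dr/\omega(r)=\infty$, Osgood's lemma implies $\bar e\equiv0$.

Finally, let $\tau_N\to\tau$. By \eqref{integral}, $e_N(\tau_N)-e_N(\tau)\to0$. By \eqref{conv}, every limit in law $\vr$ of $\vr_N(\tau_N)$ then satisfies $\E\,\cE_\tau(\vr)=0$, so $\vr=\rho(\tau)$ almost surely. Thus $\vr_N(\tau_N)\to\rho(\tau)$ in probability. The asserted uniform convergence follows from the compactness of $[0,\tau_0]$ and the weak continuity of $\rho$.
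\end{proof}

\appendix
\section{Initial data}\label{app}

States with prescribed macroscopic density are built from quasi-holes in \cite{RY,OR}. They can also be produced by the dynamics.

\begin{prop}
For every $\rho_0\in\cA$ there are unit vectors $\Psi_N\in\cL_N$ such that $\vr_N\to\rho_0$ in probability.
\end{prop}

\begin{proof}
The polynomial factor of Laughlin's state is homogeneous of degree $\frac32N(N-1)$. For this state,
\[
\E\int|y|^2d\vr_N=\frac2{N^2}\Big(\frac32N(N-1)+N\Big)\to3.
\]
The minimum of $\int|y|^2\vr$ over $\cA$ equals $3$, and it is attained only by $\rho_*\mathbf 1_{\{|y|<\sqrt6\}}$. By Lemma \ref{limit} and lower semicontinuity, $\vr_N$ converges in probability to this disc, as is well known \cite{RSY}.

Let $\Omega$ be a smooth Jordan domain of area $6\pi$. Join it to the disc by a smooth isotopy $\Omega(\tau)$, $0\le\tau\le1$, dilating so that the area stays constant. The normal velocity has zero flux, so it equals $n\cdot\na^\perp V$ for some smooth compactly supported $V$. Apply Theorem \ref{main} to Laughlin's state with this $V$, with $\kappa=0$ and $\lambda=\infty$. At time $t=N$ we obtain states in $\cL_N$ whose empirical measures converge to $\rho_*\mathbf 1_\Omega$.

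These droplets are weakly dense in $\cA$. Indeed, approximate $\rho_0$ by a compactly supported density with supremum less than $\rho_*$. In each cell of a fine grid, replace it by $\rho_*$ times the indicator function of a concentric square carrying the same mass. Join the squares into a tree by thin corridors, smooth the corners, and dilate slightly to restore the area. A diagonal argument finishes the proof.
\end{proof}

\end{document}
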